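\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cl}{cl}

\title{A Barrier Algorithm for the Colorful Carath\'eodory Problem\\ and Tverberg Partitions}
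\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use a non-convex potential function to make the colorful Carath\'eodory theorem and Tverberg's theorem algorithmic, up to a factor of three. Given $3d+1$ finite subsets of $\Q^d$, each with the origin in its convex hull, our deterministic polynomial-time algorithm picks one point from each set so that the origin is in the convex hull of the picked points. To our knowledge, no polynomial-time algorithm was known for any polynomial number of sets. As a consequence, $n$ points in $\Q^d$ can be split in polynomial time into $\lceil n/(3(d+1))\rceil$ parts whose convex hulls intersect. Earlier polynomial-time guarantees were at best of order $n/d^2$. The case of $d+1$ sets remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The colorful Carath\'eodory theorem \cite{Bar82} is one of the basic existence results of convex geometry. It implies Tverberg's theorem \cite{Tve66,Sar92}, and through it the existence of centerpoints. Its proof gives no efficient algorithm in high dimension, and the complexity of the search problem has been open since the work of B\'ar\'any and Onn \cite{BO97}. We show that the problem is solvable in polynomial time once the number of colors is about three times the number needed for existence.

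Let $C_1,\dots,C_N\subset\R^d$ be finite sets, called \emph{color classes}. The task is to
\begin{equation}\label{eq:CC}\tag{CC}
\text{find } a_1\in C_1,\dots,a_N\in C_N\quad\text{s.t.: } 0\in\conv\{a_1,\dots,a_N\}.
\end{equation}
If $0\in\conv C_i$ for all $i$, a solution exists whenever $N\ge d+1$. We work under the following hypotheses.

\begin{assumption}\label{ass:1}
\begin{enumerate}
\item $N\ge 3d+1$, and $0\in\conv C_i$ for every $i$;
\item all input points are non-zero integer vectors of Euclidean norm at most $R$, where $R$ is a positive integer.
\end{enumerate}
\end{assumption}

The second item is only a normalization. Multiplying a point by a positive number does not change which sets have the origin in their convex hull, and \eqref{eq:CC} is trivial if some class contains the zero vector.

Our main tool is a log-determinant potential, which can be written in the form used in the barrier framework of Dvurechensky and Staudigl \cite{DS24}. They reduce a potential $f+\mu h$, where $h$ is a self-concordant barrier and $f$ may be non-convex and singular on the boundary. Step lengths, smoothness and second-order stationarity are all measured in the local norm of $h$. Following them, we use such a local norm for the weights of a partial selection.

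A \emph{configuration} consists of a set $S$ of colors, a point $a_i\in C_i$ for each $i\in S$, and weights $\lambda\in\R^S_{++}$. Let $A$ be the matrix with columns $a_i$, $i\in S$. With $h(\lambda)=-\sum_i\ln\lambda_i$ and $H(\lambda)=\nabla^2h(\lambda)$, our \emph{potential function} is
\begin{equation}\label{eq:potential}
F(\lambda)=f(\lambda)+2h(\lambda),\qquad
f(\lambda)=\tfrac12\norm{A\lambda}^2-\ln\det\big(H(\lambda)+A^\top A\big).
\end{equation}
By the identity $\det(I+XY)=\det(I+YX)$, this is the same as
\begin{equation}\label{eq:potential2}
F(\lambda)=\tfrac12\Big\lVert\sum_{i\in S}\lambda_ia_i\Big\rVert^2-\ln\det\Big(I+\sum_{i\in S}\lambda_i^2a_ia_i^\top\Big).
\end{equation}
Three properties make this potential suitable for \eqref{eq:CC}.
\begin{enumerate}
\item With the parameter $\mu=2$, the singularities of $f$ and $\mu h$ cancel. Points can therefore enter and leave the configuration at a small cost.
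\item If a color is unused, one of its points can be inserted so that $F$ drops by an amount that depends only on $d$.
\item If more than $3d$ colors are used, $F$ has a direction of negative curvature that keeps $A\lambda$ fixed. So non-convexity is what keeps the configuration small.
\end{enumerate}
With $3d+1$ colors, the second or the third property always applies. The potential keeps decreasing, and it can be very negative only if the selected points have a non-negative linear dependence.

\paragraph{Related works.}
The monograph \cite{Mat02} covers the existence theorems. We discuss only algorithms whose input includes the dimension.

\textbf{Colorful selections.}
B\'ar\'any and Onn \cite{BO97} give pivoting algorithms for $N=d+1$ whose running time is polynomial in $1/\eps$ for an $\eps$-approximate solution. For exact solutions their running time depends polynomially on a condition number, which can be exponential in the input size. The problem belongs to PPAD${}\cap{}$PLS \cite{MMSS17}. The closest work to ours is by Mulzer and Stein \cite{MS18}, who study two relaxations. With $\Theta(d^2\log d)$ colors they solve \eqref{eq:CC} in quasi-polynomial time, with a factor $d^{O(\log d)}$. With $d+1$ colors they give a polynomial-time algorithm that may take $\lceil\eps d\rceil$ points from each class, for any fixed $\eps>0$. This leaves open whether polynomially many colors, or $o(d)$ points per class, suffice for polynomial time.

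\textbf{Tverberg partitions.}
Any $n$ points in $\R^d$ can be split into $\lceil n/(d+1)\rceil$ parts with intersecting convex hulls \cite{Tve66}, and this number is optimal. Miller and Sheehy \cite{MSh10} find $\lceil n/(2(d+1)^2)\rceil$ parts in time $n^{O(\log d)}$. Mulzer and Werner \cite{MW13} find $\lceil n/(4(d+1)^3)\rceil$ parts in time $d^{O(\log d)}n$. Har-Peled and Zhou \cite{HZ21} give algorithms polynomial in both $n$ and $d$, with a denominator at least quadratic in $d$. Cherapanamjeri \cite{Che24} computes a point of halfspace depth $\Omega(n/d)$ in randomized polynomial time. Repeatedly removing a simplex that contains this point yields $\Omega(n/d^2)$ parts.

\textbf{Barrier algorithms.}
Besides \cite{DS24}, we borrow three ideas. Log-determinant potentials, and the rule of discarding vectors of small leverage, come from Vaidya's cutting-plane method \cite{Vai96}. Anstreicher \cite{Ans99} showed that this method can run with $25d$ stored cuts. Our insertion step plays the role of a cut; we have not seen this connection to \eqref{eq:CC} in the literature. The use of second-order conditions to bound the support of a solution is known from $\ell_p$ minimization \cite{CXY10}. Finding a direction in a subspace by a trace estimate is common in algorithmic discrepancy theory, see e.g.\ \cite{LRR17}.

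\paragraph{Contributions.}
We give polynomial-time algorithms for both relaxations of \eqref{eq:CC} and for Tverberg partitions. Each is within a factor of three of the corresponding existence theorem.

\textbf{Optimality conditions.}
We prove that a second-order stationary point of $F$ has at most $3d$ positive weights. On any larger support we construct a direction of negative curvature (Theorem~\ref{th:curv}).

\textbf{Barrier algorithm.}
Under Assumption~\ref{ass:1}, Algorithm~1 finds a selection whose convex hull is within distance $\eps R$ of the origin in $O(d^{11}\log(2/\eps))$ iterations. It solves \eqref{eq:CC} exactly in deterministic polynomial time (Theorem~\ref{th:main}).

\textbf{Consequences.}
In polynomial time we find Tverberg partitions with $\lceil n/(3(d+1))\rceil$ parts, and selections with at most three points from each of $d+1$ classes. The method also works when colors are replaced by a matroid (Section~\ref{sec:applications}).

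We do not solve \eqref{eq:CC} for $N=d+1$. Our running time depends on $\log R$, and we have not tried to optimize its exponents.

\paragraph{Notation.}
We write $\norm{\cdot}$ for the Euclidean norm, and $\norm{\cdot}_F$ and $\norm{\cdot}_{\mathrm{op}}$ for the Frobenius and operator norms. For a configuration we put
\[
x_i=\lambda_ia_i,\qquad r=\sum_{i\in S}x_i,\qquad M=I+\sum_{i\in S}x_ix_i^\top,\qquad v_i=M^{-1/2}x_i,\qquad\sigma_i=\norm{v_i}^2 .
\]
Thus $F=\frac12\norm r^2-\ln\det M$, and $F=0$ for the empty configuration. The number $\sigma_i>0$ is the \emph{leverage} of $i$. For $\delta\in\R^S$ we define
\[
\norm\delta_\sigma^2=\sum_i\sigma_i\delta_i^2,\qquad
V(\delta)=\sum_i\delta_iv_iv_i^\top,\qquad
M(\delta)=I+\sum_i(1+\delta_i)^2x_ix_i^\top .
\]
Finally, $\mathsf L_0=\{\delta\in\R^S:\sum_i\delta_ix_i=0\}$.

\paragraph{The barrier and its local norm.}
The barrier $h$ defines the local norm $\norm w_\lambda=\inner{H(\lambda)w,w}^{1/2}$. We write steps in relative form, $w=\lambda\circ\delta$, where $\circ$ is the entrywise product. Then $\norm w_\lambda=\norm\delta$, and $Aw=0$ if and only if $\delta\in\mathsf L_0$. The new weights $\lambda\circ(1+\delta)$ are positive whenever $\norm\delta_\infty<1$, and in particular on the Dikin ellipsoid $\norm\delta<1$. Appendix~\ref{app:aux} collects the facts on leverages that we need.

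\section{Approximate Optimality Conditions}
\label{sec:optimality}

We use the second-order condition of \cite{DS24}, applied to the whole potential.

\begin{definition}\label{def:SO}
Given $\eps_2\ge0$, a configuration is \emph{$\eps_2$-second-order stationary} if
\[
\nabla^2F(\lambda)+\sqrt{\eps_2}\,H(\lambda)\succeq0\quad\text{on }\ker A .
\]
\end{definition}

The next result shows that this condition fails for large configurations, unless some point has negligible leverage.

\begin{theorem}\label{th:curv}
Let $|S|\ge3d+1$. Then there is a non-zero $\delta\in\mathsf L_0$ with
\begin{equation}\label{eq:direction}
\norm{V(\delta)}_F^2\le\frac d{2d+1}\norm\delta_\sigma^2 .
\end{equation}
For rational weights, such a $\delta$ can be computed in polynomial time. It satisfies
\begin{equation}\label{eq:negcurv}
\nabla^2F(\lambda)[\lambda\circ\delta,\lambda\circ\delta]\le-\frac2{2d+1}\norm\delta_\sigma^2 .
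\end{equation}
Consequently, an $\eps_2$-second-order stationary configuration has $|S|\le3d$ or $\min_i\sigma_i\le(d+\frac12)\sqrt{\eps_2}$.
\end{theorem}

The proof, given in Appendix~\ref{app:curv}, counts dimensions. Along $\mathsf L_0$, the second derivative of $F$ equals $4\norm{V(\delta)}_F^2-2\norm\delta_\sigma^2$. The quadratic form $\norm{V(\delta)}_F^2$ has trace at most $d$ relative to $\norm\delta_\sigma^2$. So the curvature is negative somewhere on every subspace of $\mathsf L_0$ of dimension $2d+1$. The linear constraints that define $\mathsf L_0$ cost another $d$ dimensions, which explains the number $3d+1$.

\section{The Barrier Algorithm}
\label{sec:algorithm}

\subsection{Local Smoothness}

The weights in our algorithm can differ by exponentially large factors. In relative coordinates, however, $F$ obeys estimates that do not depend on the weights or on the input points. They take the place of the local smoothness assumptions in \cite{DS24}.

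\begin{proposition}\label{prop:smooth}
Let $\norm\delta_\infty\le s<1/3$. Then
\begin{equation}\label{eq:first}
\ln\det M(\delta)\ge\ln\det M+2\sum_i\sigma_i\ln(1+\delta_i).
\end{equation}
If in addition $\delta\in\mathsf L_0$, then
\begin{equation}\label{eq:second}
F(\lambda\circ(1+\delta))\le F(\lambda)-2\sum_i\sigma_i\delta_i-\norm\delta_\sigma^2
+\frac{\big(2\norm{V(\delta)}_F+s\norm\delta_\sigma\big)^2}{2(1-3s)} .
\end{equation}
\end{proposition}

\subsection{Algorithm and Its Complexity}

We fix the step-size $\eta$, the leverage threshold $\theta$ and the rounding precision $\gamma$ as
\begin{equation}\label{eq:param}
\eta=\frac1{60d},\qquad\theta=\frac{\eta^7}{40},\qquad\gamma=\frac{\eta^{12}}R .
\end{equation}

\paragraph{Defining the search direction.}
Suppose that we add a weighted point $z$ to the configuration. We compensate for it by the least-squares correction
\begin{equation}\label{eq:balance}
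u=M^{-1}z,\qquad\delta_i=-\inner{x_i,u}\quad(i\in S).
\end{equation}
Since $\sum_i\delta_ix_i=-(M-I)u=u-z$, we have
\begin{equation}\label{eq:balance2}
z+\sum_i(1+\delta_i)x_i=r+u,\qquad\norm\delta^2+\norm u^2=\inner{M^{-1}z,z}.
\end{equation}
To first order in $z$, this move changes $F$ by $\inner{y,z}$, where
\begin{equation}\label{eq:y}
y=M^{-1}\Big(r+2\sum_i\sigma_ix_i\Big).
\end{equation}
Every color class contains a point $a$ with $\inner{y,a}\le0$, because its convex hull contains the origin. We take $z$ to be a positive multiple of such a point from an unused class. If no class is unused, we move along the direction of Theorem~\ref{th:curv}.

\paragraph{Defining the step-size.}
In both cases the first-order term is non-positive, and the guaranteed decrease comes from the second-order term. That term has a relative margin of order $1/d$. A step of relative size $\eta$ keeps the higher-order terms below this margin.

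\paragraph{Algorithm.}
Two more operations are needed. One keeps $r$ bounded, and the other removes points of negligible leverage.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1.} Colorful Barrier Method

\smallskip
\textbf{Data:} classes $C_1,\dots,C_N$ and a rational tolerance $\eps\in(0,1]$.

\textbf{Result:} a configuration with $S\neq\emptyset$ and $\norm r\le\eps R\sum_i\lambda_i$.

\smallskip
Set $S=\emptyset$. Repeat the following until $S\ne\emptyset$ and $\norm r\le\eps R\sum_i\lambda_i$. Perform the first applicable step among 1--4, and then round every weight up to a multiple of $\gamma$.
\begin{enumerate}
\item \emph{Scaling.} If $\norm r^2>4d$, halve all weights.
\item \emph{Deletion.} If $\sigma_j<\theta$ for some $j\in S$, put $u=(M-x_jx_j^\top)^{-1}x_j$. Remove $j$ from $S$, and multiply each remaining weight $\lambda_i$ by $1+\inner{x_i,u}$.
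\item \emph{Insertion.} If $|S|\le3d$, choose a color $j\notin S$ and a point $a_j\in C_j$ with $\inner{y,a_j}\le0$, for $y$ in \eqref{eq:y}. Let $t$ be an integer power of two with
\[
\eta^2/4\le t^2\inner{M^{-1}a_j,a_j}\le\eta^2 .
\]
Compute $\delta$ by \eqref{eq:balance} with $z=ta_j$. Replace $\lambda$ by $\lambda\circ(1+\delta)$, and add $j$ to $S$ with weight $t$.
\item \emph{Curvature step.} Otherwise, compute $\delta$ as in Theorem~\ref{th:curv}. Scale it so that $\norm\delta_\infty=\eta$ and $\sum_i\sigma_i\delta_i\ge0$. Replace $\lambda$ by $\lambda\circ(1+\delta)$.
\end{enumerate}
\end{minipage}}
\end{center}

\paragraph{Complexity bound.}
The following theorem is our main result.

\begin{theorem}\label{th:main}
Let Assumption~\ref{ass:1} hold, and let $\eps\in(0,1]$ be rational. Algorithm~1 stops after at most
\begin{equation}\label{eq:K}
1+4\,(60d)^{10}\,d\,\ln(10/\eps^2)
\end{equation}
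iterations. Each iteration takes time polynomial in the encoding length of the classes and of $\eps$. The output contains at most one point from each class, and its convex hull is within distance $\eps R$ of the origin.

For $\eps=(2R)^{-d}$, this convex hull contains the origin. Hence \eqref{eq:CC} is solved in deterministic polynomial time, using $O(d^{12}\log(2R))$ iterations.
\end{theorem}

\begin{remark}
Points for the colors outside $S$ are chosen arbitrarily. In the exact case, one linear program gives the coefficients of a convex combination that equals zero and uses at most $d+1$ of the selected points.
\end{remark}

\begin{remark}
The algorithm accesses a class only by asking for a point $a$ with $\inner{y,a}\le0$. The classes may therefore be exponentially large, provided that $R$ is known and such a point can be found efficiently.
\end{remark}

\paragraph{Sketch of the proof of Theorem~\ref{th:main}.}
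We first check that the weights stay positive and that $\norm r\le3\sqrt d$ throughout. We then estimate the effect of each step on $F$. An insertion gains at least $\eta^3$, and a deletion loses at most $\eta^3/4$. Scaling and curvature steps gain at least $3\eta^{10}/8$. Hence $F+\frac12\eta^3|S|$ drops by a fixed amount in every iteration, even after rounding. While the stopping test fails, the bound on $r$ also bounds the weights, and so $F\ge-d\ln(10/\eps^2)$. This limits the number of iterations. Exactness follows because an integer polytope that misses the origin cannot come very close to it. Appendix~\ref{app:main} contains the details.

\section{Tverberg Partitions and Other Consequences}
\label{sec:applications}

Sarkaria's tensor construction \cite{Sar92}, in the form given in \cite{BO97}, turns each input point of a Tverberg problem into a color class. A linear bound on the number of colors therefore gives a linear bound on the number of points.

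\begin{theorem}\label{th:tverberg}
There is a deterministic polynomial-time algorithm that takes $n\ge1$ points in $\Q^d$, partitions them into
\[
k=\Big\lceil\frac n{3(d+1)}\Big\rceil
\]
parts, and returns a point that lies in the convex hull of every part.
\end{theorem}

Every closed halfspace that contains the returned point contains an input point from each part. The point thus has halfspace depth at least $k$, and the partition certifies this.

The next statement replaces the bound $\lceil\eps d\rceil$ of \cite{MS18} by a constant.

\begin{corollary}\label{cor:three}
Let $C_1,\dots,C_{d+1}\subset\Q^d$ be finite sets with $0\in\conv C_i$ for all $i$. In polynomial time one can choose at most three points from each set so that the origin is in the convex hull of the chosen points.
\end{corollary}

Kalai and Meshulam \cite{KM05} extended the colorful theorems to matroids. The algorithm extends in the same way. We write $\cl$ for the closure operator of a matroid.

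\begin{corollary}\label{cor:matroid}
Let a matroid on a finite set $X\subset\Q^d$ be given by an independence oracle. Suppose that $0\in\conv(X\setminus\cl(S))$ for every independent set $S$ with $|S|\le3d$. Then an independent set with the origin in its convex hull can be found in polynomial time.
\end{corollary}

The proofs are in Appendix~\ref{app:applications}.

\section{Conclusion}

We have shown that $3d+1$ colors suffice to solve the colorful Carath\'eodory problem in polynomial time, and that Tverberg's bound can be reached efficiently up to a factor of three. Both results follow from reducing one non-convex potential in the local norm of the logarithmic barrier. The factor three comes from the dimension count in Theorem~\ref{th:curv}. Lowering it to one, and removing the dependence on $\log R$ for Tverberg partitions, are natural next questions.

\appendix

\section{Auxiliary Facts}
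\label{app:aux}

We use the scalar inequality
\begin{equation}\label{eq:log}
\ln(1+e)\ge e-\frac{e^2}{2(1-s)}\qquad\text{for }|e|\le s<1,
\end{equation}
which follows from the power series of the logarithm.

\begin{lemma}\label{lem:lev}
Every configuration has the following properties.
\begin{enumerate}
\item[(a)] $\sigma_i<1$ for all $i$, and $\sum_i\sigma_i\le d$.
\item[(b)] $\norm{V(c)}_{\mathrm{op}}\le\norm c_\infty$ and $\norm{V(c)}_F\le\norm c_\sigma$ for all $c\in\R^S$.
\item[(c)] $1-\sigma_j\ge1/(\norm r^2+|S|)$ for all $j\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_iv_iv_i^\top=I-M^{-1}\prec I$. This gives (a) and the first bound in (b). It also gives $\sum_j\inner{v_i,v_j}^2\le\sigma_i$. Therefore
\[
\norm{V(c)}_F^2=\sum_{i,j}c_ic_j\inner{v_i,v_j}^2\le\sum_{i,j}\frac{c_i^2+c_j^2}2\inner{v_i,v_j}^2\le\norm c_\sigma^2 .
\]

For (c), put $M_-=M-x_jx_j^\top$ and $\tau=\inner{M_-^{-1}x_j,x_j}$. The Sherman--Morrison formula gives
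\begin{equation}\label{eq:SM}
\sigma_j=\frac\tau{1+\tau}.
\end{equation}
Since $x_j=r-\sum_{i\ne j}x_i$, the Cauchy--Schwarz inequality shows that for every $p\in\R^d$,
\[
\inner{x_j,p}^2\le\big(\norm r^2+|S|-1\big)\Big(\norm p^2+\sum_{i\ne j}\inner{x_i,p}^2\Big)
=\big(\norm r^2+|S|-1\big)\inner{M_-p,p}.
\]
Taking $p=M_-^{-1}x_j$ yields $\tau\le\norm r^2+|S|-1$. Now (c) follows from \eqref{eq:SM}.
\end{proof}

\begin{lemma}\label{lem:dist}
Let $X\subset\Z^d$ be a non-empty finite set of vectors of norm at most $R$. If $0\notin\conv X$, then every point of $\conv X$ has norm at least $(2R)^{-(d-1)}$.
\end{lemma}

\begin{proof}
Let $p\ne0$ be the point of $\conv X$ nearest to the origin. It lies in the relative interior of a simplex with affinely independent vertices $b_0,\dots,b_l\in X$. So $p$ is also the nearest point of their affine hull. This affine hull misses the origin. Hence $b_0,\dots,b_l$ are linearly independent and $l\le d-1$. Writing $G$ for the Gram determinant, we have
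\[
\norm p^2=\frac{G(b_0,\dots,b_l)}{G(b_1-b_0,\dots,b_l-b_0)} .
\]
The numerator is a positive integer. The denominator is at most $(2R)^{2l}$ by Hadamard's inequality.
\end{proof}

\section{Proof of Theorem \ref{th:curv}}
\label{app:curv}

Let $W$ be the matrix with entries $W_{ij}=\inner{v_i,v_j}^2/\sqrt{\sigma_i\sigma_j}$. It is the Gram matrix of the matrices $v_iv_i^\top/\sqrt{\sigma_i}$, so $W\succeq0$. Moreover, $\tr W=\sum_i\sigma_i\le d$.

The space $\mathsf L_0$ has dimension at least $|S|-d\ge2d+1$. Choose non-zero vectors $\delta^1,\dots,\delta^{2d+1}\in\mathsf L_0$ that are orthogonal for the inner product $\sum_i\sigma_i\delta_i\delta_i'$. The vectors $e^l=\diag(\sigma)^{1/2}\delta^l/\norm{\delta^l}_\sigma$ are orthonormal, and so
\[
\sum_{l=1}^{2d+1}\frac{\norm{V(\delta^l)}_F^2}{\norm{\delta^l}_\sigma^2}
=\sum_{l=1}^{2d+1}\inner{We^l,e^l}\le\tr W\le d .
\]
Thus one of the $\delta^l$ satisfies \eqref{eq:direction}.

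For rational weights, the numbers $\inner{v_i,v_j}=\inner{M^{-1}x_i,x_j}$ are rational. Gaussian elimination and Gram--Schmidt orthogonalization without normalization produce rational vectors $\delta^l$ in polynomial time. We then test \eqref{eq:direction} for each of them.

To compute the curvature, note that
\begin{equation}\label{eq:E}
M^{-1/2}M(\delta)M^{-1/2}=I+E,\qquad E=2V(\delta)+V(\delta\circ\delta),\qquad
\tr E=2\sum_i\sigma_i\delta_i+\norm\delta_\sigma^2 .
\end{equation}
For $\delta\in\mathsf L_0$ the vector $r$ does not change. Expanding $\ln\det(I+E)=\tr E-\frac12\tr E^2+O(\norm E_F^3)$ gives
\[
\nabla^2F(\lambda)[\lambda\circ\delta,\lambda\circ\delta]=4\norm{V(\delta)}_F^2-2\norm\delta_\sigma^2 .
\]
Together with \eqref{eq:direction}, this proves \eqref{eq:negcurv}. The last claim follows from $\norm\delta_\sigma^2\ge\min_i\sigma_i\cdot\norm\delta^2$ and $\inner{H(\lambda)(\lambda\circ\delta),\lambda\circ\delta}=\norm\delta^2$. \qed

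\section{Missing Proofs from Section \ref{sec:algorithm}}
\label{app:main}

\subsection{Proof of Proposition \ref{prop:smooth}}

By the Cauchy--Binet formula, $\det(I+\sum_ie^{t_i}x_ix_i^\top)$ is a non-negative combination of exponentials of linear functions of $t$. Its logarithm is therefore convex in $t$, and the gradient of the logarithm at $t=0$ is $\sigma$. The tangent inequality at $t=0$, evaluated at $t_i=2\ln(1+\delta_i)$, is \eqref{eq:first}.

Now let $\delta\in\mathsf L_0$, and let $E$ be as in \eqref{eq:E}. Lemma~\ref{lem:lev}(b) gives
\[
\norm E_{\mathrm{op}}\le2s+s^2\le3s,\qquad\norm E_F\le2\norm{V(\delta)}_F+s\norm\delta_\sigma .
\]
Applying \eqref{eq:log} to the eigenvalues of $E$, we get
\[
\ln\det(I+E)\ge\tr E-\frac{\norm E_F^2}{2(1-3s)} .
\]
Since $r$ does not change, this is \eqref{eq:second}. \qed

\subsection{Proof of Theorem \ref{th:main}}

\subsubsection{Interior-Point Property of the Iterates}

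An insertion happens only if $|S|\le3d<N$, so an unused color exists. It follows that $|S|\le3d+1\le4d$ at all times, and that no color is used twice. The number $t$ exists because $a_j\neq0$ and doubling $t$ multiplies $t^2$ by four. A curvature step happens only if $|S|=3d+1$, so Theorem~\ref{th:curv} applies.

We next check the weights and the vector $r$.

In an insertion, \eqref{eq:balance2} gives $\norm\delta^2+\norm u^2\le\eta^2$, and $r$ becomes $r+u$.

In a deletion, put $M_-=M-x_jx_j^\top$, $\tau=\inner{M_-^{-1}x_j,x_j}$, and $\delta_i=\inner{x_i,u}$ for $i\ne j$. By \eqref{eq:SM} we have $\tau=\sigma_j/(1-\sigma_j)\le2\theta$. Since $M_-u=x_j$,
\begin{equation}\label{eq:del}
\norm\delta^2+\norm u^2=\tau\le2\theta\le\eta^2,\qquad\sum_{i\ne j}(1+\delta_i)x_i=r-u .
\end{equation}

In a curvature step, $\norm\delta_\infty=\eta$ and $r$ does not change.

So all weights stay positive. Steps 2--4 start from $\norm r\le2\sqrt d$ and move $r$ by at most $\eta$, while step 1 halves $r$. Rounding moves $r$ by at most $4d\gamma R=4d\eta^{12}<1/2$. By induction,
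\begin{equation}\label{eq:rbound}
\norm r\le2\sqrt d+1\le3\sqrt d
\end{equation}
holds throughout. It also holds on the segment between the unrounded and the rounded weights.

\subsubsection{Per-Iteration Decrease of the Potential}

Let $F^+$ denote the potential after a step and before rounding.

\paragraph{Scaling.}
The new matrix is $I+\frac14(M-I)\succeq\frac14M$. Since $\norm r^2>4d$,
\begin{equation}\label{eq:dec1}
F^+-F\le-\tfrac38\norm r^2+d\ln4\le-\big(\tfrac32-\ln4\big)d\le-\tfrac1{10}.
\end{equation}

\paragraph{Deletion.}
We use the notation of \eqref{eq:del}. Let $\sigma_i^-$ be the leverages of the configuration without $j$, before the weights are corrected. Let $M^+$ be the matrix after the correction. We apply \eqref{eq:first} to the configuration without $j$. Using $|\ln(1+\delta_i)|\le2|\delta_i|$ and $\sum_i(\sigma_i^-)^2\le d$, we get
\[
\ln\det M^+\ge\ln\det M_--4\sum_{i\ne j}\sigma_i^-|\delta_i|\ge\ln\det M_--4\sqrt{d\tau}.
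\]
Moreover, $\ln\det M=\ln\det M_-+\ln(1+\tau)\le\ln\det M_-+\tau$. Since $\norm r\le2\sqrt d$, we also have
\[
\tfrac12\norm{r-u}^2-\tfrac12\norm r^2\le2\sqrt{d\tau}+\tfrac12\tau .
\]
By \eqref{eq:param}, $2d\theta=\eta^6/1200$. Adding the estimates gives
\begin{equation}\label{eq:dec2}
F^+-F\le6\sqrt{d\tau}+\tfrac32\tau\le8\sqrt{2d\theta}\le\tfrac14\eta^3 .
\end{equation}

\paragraph{Insertion.}
Put $s=\inner{M^{-1}z,z}^{1/2}\in[\eta/2,\eta]$ and $\kappa=1/(7d)$. Here $\norm r^2\le4d$ and $|S|\le3d$, so Lemma~\ref{lem:lev}(c) gives $\sigma_i\le1-\kappa$ for all $i\in S$. By \eqref{eq:balance2}, $\norm\delta^2+\norm u^2=s^2$, and
\[
F^+=\tfrac12\norm{r+u}^2-\ln\det M(\delta)-\ln\big(1+\inner{M(\delta)^{-1}z,z}\big).
\]
We bound the first two terms using \eqref{eq:first} and \eqref{eq:log}:
\[
\tfrac12\norm{r+u}^2-\ln\det M(\delta)
\le F+\Big(\inner{r,u}-2\sum_i\sigma_i\delta_i\Big)+\tfrac12\norm u^2+\frac{\norm\delta_\sigma^2}{1-s}.
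\]
By \eqref{eq:balance} and \eqref{eq:y}, the expression in parentheses equals $\inner{y,z}$, which is non-positive. Since $\frac12\le1-\kappa$,
\[
\tfrac12\norm u^2+\frac{\norm\delta_\sigma^2}{1-s}\le\frac{1-\kappa}{1-s}\,s^2\le(1-\kappa+2s)s^2 .
\]
For the last term of $F^+$ we use $M(\delta)\preceq(1+s)^2M$ and $\ln(1+w)\ge w/(1+w)$:
\[
\ln\big(1+\inner{M(\delta)^{-1}z,z}\big)\ge\frac{s^2}{(1+s)^2+s^2}\ge(1-2s)s^2 .
\]
Since $\kappa\ge8\eta$ and $\eta/2\le s\le\eta$, we conclude that
\begin{equation}\label{eq:dec3}
F^+-F\le-(\kappa-4s)s^2\le-4\eta\cdot\frac{\eta^2}4=-\eta^3 .
\end{equation}

\paragraph{Curvature step.}
Put $\rho=\sqrt{d/(2d+1)}$, so that $\norm{V(\delta)}_F\le\rho\norm\delta_\sigma$. We have $2\rho<\sqrt2$ and $1/(2d+1)\ge20\eta$. Hence
\[
\tfrac12(2\rho+\eta)^2=1-\frac1{2d+1}+2\rho\eta+\tfrac12\eta^2\le1-18\eta .
\]
No deletion was possible, so all leverages are at least $\theta$, and $\norm\delta_\sigma^2\ge\theta\eta^2$. Now \eqref{eq:second} with $s=\eta$ and the choice of sign give
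\begin{equation}\label{eq:dec4}
F^+-F\le-\Big(1-\frac{1-18\eta}{1-3\eta}\Big)\norm\delta_\sigma^2\le-15\theta\eta^3=-\tfrac38\eta^{10}.
\end{equation}

\paragraph{Rounding.}
From \eqref{eq:potential2}, $\partial F/\partial\lambda_i=\inner{r-2M^{-1}x_i,a_i}$. Since $M\succeq I$, we have $\norm{M^{-1}x_i}^2\le\sigma_i<1$. By \eqref{eq:rbound}, each partial derivative is at most $(3\sqrt d+2)R\le5dR$ in absolute value along the rounding segment. Thus rounding increases $F$ by at most
\begin{equation}\label{eq:dec5}
4d\cdot\gamma\cdot5dR=20d^2\eta^{12}\le\tfrac1{100}\eta^{10}.
\end{equation}

\subsubsection{Bound for the Number of Iterations}

Let $\Psi=F+\frac12\eta^3|S|$. Initially $\Psi=0$. By \eqref{eq:dec1}--\eqref{eq:dec4}, steps 1, 2, 3 and 4 decrease $\Psi$ by at least $\frac1{10}$, $\frac14\eta^3$, $\frac12\eta^3$ and $\frac38\eta^{10}$, respectively. Taking \eqref{eq:dec5} into account, every iteration decreases $\Psi$ by at least $\frac14\eta^{10}$.

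Suppose that the stopping test fails after $K$ iterations. Then $S$ is empty or $\norm r>\eps R\sum_i\lambda_i$. In either case \eqref{eq:rbound} gives
\begin{equation}\label{eq:weights}
\sum_i\norm{x_i}\le R\sum_i\lambda_i\le\frac{3\sqrt d}\eps .
\end{equation}
So $\tr M\le d(1+9/\eps^2)$. The inequality of arithmetic and geometric means gives $\det M\le(10/\eps^2)^d$. Therefore
\[
-\tfrac14K\eta^{10}\ge\Psi\ge F\ge-d\ln(10/\eps^2).
\]
This proves \eqref{eq:K}.

\subsubsection{Cost of an Iteration}

At the start of each iteration the weights are multiples of $\gamma$ and satisfy \eqref{eq:weights}. They can thus be stored with $O(\log(2dR/\eps))$ bits each. The quantities $r$, $M$, $M^{-1}$, $\sigma_i$, $y$, $u$ and $\delta$ are rational, and they are computed from the weights by linear algebra in polynomial time.

The number $\inner{M^{-1}a_j,a_j}$ lies between $1/\tr M$ and $R^2$. Hence $t$ is found after $O(\log(2dR/\eps))$ doublings or halvings. All tests compare rational numbers, after squaring where needed. The algorithm never evaluates $F$. So each iteration takes polynomial time.

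\subsubsection{Generating an Exact Solution}

When the algorithm stops, $r/\sum_i\lambda_i$ is a convex combination of the selected points, and its norm is at most $\eps R$. For $\eps=(2R)^{-d}$ we have $\eps R<(2R)^{-(d-1)}$. Lemma~\ref{lem:dist} then shows that $0\in\conv\{a_i:i\in S\}$. For this $\eps$, the bound \eqref{eq:K} is $O(d^{12}\log(2R))$. \qed

\section{Missing Proofs from Section \ref{sec:applications}}
\label{app:applications}

\paragraph{Proof of Theorem \ref{th:tverberg}.}
The case $k=1$ is trivial, so let $k\ge2$. Denote the input points by $p_1,\dots,p_n$, and put $\hat p_i=(p_i,1)\in\Q^{d+1}$. Let $q_1,\dots,q_{k-1}$ be the standard basis of $\R^{k-1}$, and let $q_k=-(q_1+\dots+q_{k-1})$. Define
\[
C_i=\{\hat p_iq_j^\top:j=1,\dots,k\}\subset\Q^{D},\qquad D=(d+1)(k-1).
\]
The points of each class are non-zero and sum to zero, so $0\in\conv C_i$. By the choice of $k$ we have $n>3(d+1)(k-1)$, that is, $n\ge3D+1$.

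We clear denominators and apply Theorem~\ref{th:main} in dimension $D$. This gives indices $j(1),\dots,j(n)$. Linear programming then gives coefficients $\alpha_i\ge0$, not all zero, with $\sum_i\alpha_i\hat p_iq_{j(i)}^\top=0$.

Let $P_j=\{i:j(i)=j\}$ and $w_j=\sum_{i\in P_j}\alpha_i\hat p_i$. For $j<k$, the $j$-th column of the matrix equation reads $w_j-w_k=0$. So all the vectors $w_j$ are equal. Their last coordinates add up to $\sum_i\alpha_i>0$, so the common last coordinate $\beta$ is positive. The point
\[
\frac1\beta\sum_{i\in P_j}\alpha_ip_i
\]
does not depend on $j$, and it lies in $\conv\{p_i:i\in P_j\}$ for every $j$. \qed

\paragraph{Proof of Corollary \ref{cor:three}.}
Take three copies of each class. This gives $3d+3\ge3d+1$ classes, to which Theorem~\ref{th:main} applies after the normalization of Assumption~\ref{ass:1}. \qed

\paragraph{Proof of Corollary \ref{cor:matroid}.}
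If the zero vector belongs to $X$ and is not a loop, return it. Otherwise clear denominators and run Algorithm~1 with $S$ an independent subset of $X$. In an insertion, choose the new point from $X\setminus\cl(S)$. This set contains no loops, so its points are non-zero. By hypothesis it contains a point $a$ with $\inner{y,a}\le0$, and the oracle finds one with at most $|X|$ calls. Insertions and deletions keep $S$ independent. The proof of Theorem~\ref{th:main} uses the colors only to supply such a point, so it applies unchanged. \qed

\end{document}
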